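\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{assumption}[definition]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\f}{\mathfrak f}
\newcommand{\vv}{\mathfrak v}
\newcommand{\m}{\mathsf m}
\newcommand{\cL}{\mathcal L}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\hT}{\widehat T}
\newcommand{\tS}{\widetilde S}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ve}{\varepsilon}

\title{Local limit theorems for nilpotent extensions of expanding maps}
\author{Claude}
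\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the local limit theorem for products $S_n=f_0(x_0)\cdots f_{n-1}(x_{n-1})$, where $(x_j)$ is an orbit of a non-stationary subshift of finite type and the $f_j$ are uniformly H\"older functions with values in a compactly generated nilpotent group. We assume that the abelianized sums have a constant drift and a linearly growing covariance. The theorem then holds if and only if no character of the group reduces the cocycle. For a single map and a single cocycle, aperiodicity is the only hypothesis. As an application we count closed geodesics in nilpotent covers of manifolds of variable negative curvature.
\end{abstract}

\tableofcontents

\section{Preliminaries and main results}

\subsection{Introduction}
Ergodic sums of a chaotic system look Gaussian at the scale of their standard deviation. The local limit theorem (LLT) says that the limiting density also predicts the probability of hitting a set of bounded size. This is what one needs to find mixing rates of infinite measure extensions, or to count orbits with prescribed holonomy. For real valued sums over one hyperbolic map the LLT is classical \cite{GH}. For systems that change in time it was proved by Dolgopyat and Sarig \cite{DS} for elliptic Markov chains, and by Dolgopyat and Hafouta \cite{DH} for sequences of expanding maps, together with a list of all obstructions. See \cite{Ha1,Ha2} for more recent results. In these works the quantity whose local law is computed lives in an abelian group.

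In a nilpotent group the product remembers the order of its factors, through iterated sums such as the L\'evy area. For independent identically distributed factors the LLT was proved by Alexopoulos \cite{Al} on discrete groups, by Breuillard \cite{Br} on the Heisenberg group, by Diaconis and Hough \cite{DiH,Ho} for centered walks, and by B\'enard and Breuillard \cite{BB} for an arbitrary drift. Random walks on nilpotent covering graphs are treated in \cite{Is}. For deterministic systems the macroscopic behavior of iterated sums is understood \cite{KM}, and Katsuda \cite{Ka} has counted closed geodesics in nilpotent covers of hyperbolic surfaces. To our knowledge, no LLT was available for H\"older cocycles with values in a non-abelian nilpotent Lie group, even over a single map.

The two standard methods do not apply. The spectral method would twist the transfer operator by infinite dimensional unitary representations, and a H\"older cocycle need not even be continuous in the resulting operator norm. The path swapping method of \cite{DiH,Ho,BB} uses the exchangeability of the factors.

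In this paper we prove the LLT for nilpotent cocycles over non-autonomous expanding systems and show that all its obstructions are abelian. One theorem covers connected groups, discrete groups and mixtures of the two, with any constant drift. In two respects our setting is narrower than earlier ones. Unlike \cite{DH}, we require linear growth of the variance. Unlike \cite{BB}, we work with finite alphabets and bounded factors.

\subsection{Sequential subshifts and nilpotent cocycles}
Consider alphabets $\mathcal A_j$, $j\ge0$, of bounded size, and $0$--$1$ transition matrices between consecutive alphabets. We assume that, for some $m_0$, every product of $m_0$ consecutive matrices is positive. Let $X_j$ be the space of admissible sequences $(\omega_j,\omega_{j+1},\dots)$ with the usual metric, and let $T_j:X_j\to X_{j+1}$ be the shift.

Let $(\mu_j)$ be sequential Gibbs measures of uniformly H\"older potentials. We use the following facts from \cite[Section 4]{DH}. We have $(T_j)_*\mu_j=\mu_{j+1}$, and cylinders of length one have measure bounded below. The transfer operators have the form $\cL_ju(x)=\sum_{T_jy=x}e^{g_j(y)}u(y)$, with $g_j$ uniformly H\"older and $\cL_j1=1$. Their compositions satisfy
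\begin{equation}\label{RPF}
\|\cL_j^nu-\mu_j(u)\|_\alpha\le C\theta^n\|u\|_\alpha,\qquad \theta<1,
\end{equation}
where $\|\cdot\|_\alpha$ is the H\"older norm. We choose $x_0$ according to $\mu_0$ and put $x_{j+1}=T_jx_j$. Conditional expectations given $x_n=x$ are always computed with the transfer operators, so they are defined for every $x$.

Let $H$ be a second countable locally compact nilpotent group. Let $\pi:H\to G$ be a proper continuous homomorphism with cocompact image, where $G\neq\{e\}$ is a connected, simply connected nilpotent Lie group. Such a $\pi$ exists whenever $H$ is compactly generated and not compact \cite{Wa,Gu}. The main examples are $H=G$, a finitely generated nilpotent group $\Gamma$, and $\Gamma\times\R$.

We identify $G$ with its Lie algebra $\g$, so that Haar measure is Lebesgue measure. We normalize Haar measure on $H$ so that $\pi(H)\backslash G$ has volume one. Fix a complement $\vv_1$ of $[\g,\g]$. For $h\in H$, let $\bar h$ be the $\vv_1$-component of $\pi(h)$.

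Let $f_j:X_j\to H$ be continuous, with $\sup_j\|\pi\circ f_j\|_\alpha<\infty$. Put
\[
S_{p,p'}=f_p(x_p)\cdots f_{p'-1}(x_{p'-1}),\qquad S_n=S_{0,n}.
\]
The skew products $\hT_j(x,h)=(T_jx,hf_j(x))$ carry $\mu_j\times dh$ to $\mu_{j+1}\times dh$. The transfer operator of $\hT^n=\hT_{n-1}\circ\dots\circ\hT_0$ is
\[
\hL^n\phi(x,h)=\E\big[\phi(x_0,hS_n^{-1})\mid x_n=x\big].
\]
The following two assumptions are in force throughout.

\begin{assumption}\label{Drift}{\bf (Constant drift).}
There is $\m\in\vv_1$ with $\mu_j(\bar f_j)=\m$ for all $j$.
\end{assumption}

\begin{assumption}\label{Var}{\bf (Growth of variance).}
There are $c>0$ and $\ell_0$ such that $\operatorname{Var}\langle u,\bar S_{p,p+\ell}\rangle\ge c\ell$ for all $p\geq 0$, all $\ell\ge\ell_0$ and all unit vectors $u\in\vv_1$.
\end{assumption}

\subsection{The CLT}
The scaling depends on the drift through the weight filtration of \cite{BB}. Give the element $\ad_\m^iU$, $U\in\vv_1$, the weight $2i+1$. Let $\g_k$ be the span of the iterated brackets of such elements with total weight at least $k$. Then
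\[
\g_1=\g,\quad \g_2=[\g,\g],\quad[\g_k,\g_l]\subset\g_{k+l},\quad[\m,\g_k]\subset\g_{k+2}.
\]
Write $\g_k=\vv_k\oplus\g_{k+1}$. Let $D_r$ be multiplication by $r^k$ on $\vv_k$, and put $d=\sum_kk\dim\vv_k$. If $\m$ is central, then $d$ is the degree of volume growth.

The limit $[U,U']_\infty=\lim_{r\to\infty}D_r^{-1}[D_rU,D_rU']$ is a Lie bracket. It defines a nilpotent group $G_\infty=(\g,*)$, and $\partial=\lim_{r\to\infty} r^2D_r^{-1}\ad_\m D_r$ is a derivation of this bracket.

Put $\tS_n=\pi(S_n)e^{-n\m}$. For $t\in[0,1]$, let $nV_n(t)$ be the covariance of $\bar S_{\lfloor nt\rfloor}$, and let $nB_n(t)$ be the mean of the $\vv_2$-component of $\tS_{\lfloor nt\rfloor}$. Call an infinite set $\mathcal N\subset\mathbb N$ \emph{convergent} if $V_n$ and $B_n$ converge pointwise along $\mathcal N$.

\begin{theorem}\label{CLT}
Every infinite subset of $\mathbb N$ has a convergent subset. If $\mathcal N$ is convergent, then the limits $V,B$ are Lipschitz, and $D_{\sqrt n}^{-1}\tS_n$ converges in law along $\mathcal N$ to $Y(1)$. Here $Y$ solves the left invariant Stratonovich equation on $G_\infty$
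\begin{equation}\label{SDE}
dY=Y\circ e^{t\partial}(dW+dB),\qquad Y(0)=0,
\end{equation}
and $W$ is the centered Gaussian process in $\vv_1$ with independent increments and covariance $V(t)$. The law of $Y(1)$ has a smooth, rapidly decreasing density $q$.
\end{theorem}

\subsection{Local limit theorems}

\begin{definition}\label{Irr}
The sequence $(f_j)$ is \emph{reducible} if there are a nontrivial continuous character $\chi$ of $H$ and measurable functions $v_j:X_j\to\mathbb S^1$ such that
\begin{equation}\label{Cohom}
v_j=\chi(f_j)\cdot v_{j+1}\circ T_j\quad\text{a.e., for all }j\ge0.
\end{equation}
Otherwise it is \emph{irreducible}.
\end{definition}

For $h\in H$ write $h^{(n)}=D_{\sqrt n}^{-1}\big(\pi(h)e^{-n\m}\big)$.

\begin{theorem}\label{LLT}
Let $\mathcal N$ be convergent and let $(f_j)$ be irreducible. Then for every $\phi\in C_c(X_0\times H)$ and every $A\ge0$,
\begin{equation}\label{LLTeq}
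\lim_{\mathcal N\ni n\to\infty}\ \sup_{x\in X_n,\ h\in H}\big(1+|h^{(n)}|\big)^A\left|n^{d/2}\hL^n\phi(x,h)-q(h^{(n)})\int\phi\,d\mu_0\,dh\right|=0.
\end{equation}
Conversely, if \eqref{LLTeq} holds for all $\phi$ and $A$, then $(f_j)$ is irreducible.
\end{theorem}

For instance, integrating over $x$ shows that for $\psi\in C_c(H)$, uniformly in $h$,
\[
n^{d/2}\,\E\,\psi(S_nh^{-1})=q(h^{(n)})\int\psi+o(1).
\]

For a single map the assumptions and the subsequence disappear. Call $f$ \emph{aperiodic} if there is no nontrivial character $\chi$ with $\chi(f)=c\,v/v\circ T$, where $c$ is a constant and $v$ is a H\"older function of modulus one.

\begin{corollary}\label{Auto}
Let $T$ be a mixing subshift of finite type with a Gibbs measure $\mu$. Let $H$ be a non-compact, compactly generated nilpotent Lie group, not necessarily connected, and let $f:X\to H$ be H\"older and aperiodic. Then \eqref{LLTeq} holds with $\mathcal N=\mathbb N$ and $\m=\mu(\bar f)$. Moreover $V(t)=tV(1)$ and $B(t)=tB(1)$.
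\end{corollary}

\begin{theorem}\label{Geod}
Let $Q$ be a closed Riemannian manifold of negative sectional curvature, and let $\mathsf h$ be the topological entropy of its geodesic flow. Let $\Gamma$ be an infinite nilpotent quotient of $\pi_1(Q)$, with growth degree $d$. There is $C>0$ such that, for every central $\gamma\in\Gamma$, the number of oriented primitive closed geodesics of length at most $t$ whose class projects to $\gamma$ is asymptotic to
\[
C\,e^{\mathsf ht}\,t^{-1-d/2}.
\]
\end{theorem}

For abelian $\Gamma$ this is due to Phillips--Sarnak, Katsuda--Sunada, Lalley and Pollicott; see \cite{Sh} and the references there. For hyperbolic surfaces it is contained in \cite{Ka}. For non-abelian $\Gamma$ in variable curvature, the earlier results known to us give the exponential growth rate \cite{DoS}.

\subsection{Obstructions to the LLT}
Equation \eqref{Cohom} contains the three obstructions of \cite{DH}. Suppose that $H=\R$ and that $tf_j$ is the sum of a constant, a $2\pi\mathbb Z$-valued function, a coboundary and the general term of an almost surely convergent series. Then $v_j$ is obtained by exponentiating the transfer function, the tail of the series and the accumulated constants.

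Characters are trivial on $[H,H]$. So Theorem \ref{LLT} says that the iterated sums create no new arithmetic obstruction. It requires no quantitative form of irreducibility, and the non-lattice behavior may build up arbitrarily slowly.

\subsection{Outline of the proofs}
The proof has two parts, and irreducibility enters only in the second.

First we prove the LLT for test functions whose Fourier transform on $\g$ is supported in a small fixed ball. As in \cite{Ho,BB}, we single out the highest layer on which the frequency is large. In place of path swaps we use the decrease of an $L^2$ norm. If this norm barely decreases over a time window, then the function in question is almost invariant under the group elements produced by resampling blocks of symbols. It is then almost invariant under their commutators. But it is also an approximate eigenfunction of these commutators, with an eigenvalue far from $1$, so it must be small. Almost invariance under words in the increments is a familiar tool for random walks, see for example \cite{Va}. The drift is handled by resampling blocks at different positions in the window.

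Second, we remove the restriction on the test functions. Every limit point of $n^{d/2}\hL^n$ is a Radon measure which, after smoothing, has a bounded tail measurable density. The first part forces the action of $H$ on the tail $\sigma$-algebra to be transitive. In a nilpotent group, a nontrivial transitive action produces a solution of \eqref{Cohom}. Identifying limit measures by a Liouville theorem is an old device in ratio limit theorems \cite{LP}, and the action on the tail is a form of Mackey's associated action.

\subsection{Plan of the paper}
Section \ref{SecEx} gives examples. Section \ref{SecBack} contains mixing and moment estimates, and the convergence in Theorem \ref{CLT}. The main estimate is proved in Section \ref{SecFourier}. Section \ref{SecCoarse} deduces the LLT at a coarse scale, and Section \ref{SecLLT} proves Theorem \ref{LLT}. Section \ref{SecIrr} proves Corollary \ref{Auto} and Theorem \ref{Geod}.

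\section{Examples and applications}\label{SecEx}

\subsection{Sequences of expanding circle maps}
Let $T_j$ be $C^2$ circle maps with $\inf|T_j'|\ge\gamma>1$ and uniformly bounded first and second derivatives. Choose an orbit $(z_j)$ and cut the $j$-th circle at $T_j^{-1}z_{j+1}$. This gives a H\"older coding by a sequence of full shifts, and the absolutely continuous equivariant measures become Gibbs measures \cite[Section 2]{DH}.

Let $H=G$, and let the $f_j$ be uniformly H\"older on the circle and satisfy Assumptions \ref{Drift} and \ref{Var}. Then irreducibility is automatic. Indeed, the characters of $G$ are $h\mapsto e^{i\langle u,\bar h\rangle}$. The circle is connected, so by \cite[Proposition 9.1]{DH} the compositions $\cL_\chi^n$ of the twisted operators $a\mapsto\cL_j(\chi(f_j)a)$ tend to zero in H\"older norm when $\chi\ne1$. A solution of \eqref{Cohom} would satisfy
\begin{equation}\label{Twist}
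\mu_0(av_0)=\mu_n\big(v_n\,\cL_\chi^na\big)\to0
\end{equation}
for every H\"older $a$, which is impossible.

For example, let $G$ be the Heisenberg group, and let $\varphi_j,\psi_j$ be two sequences of observables evaluated along the orbit. We obtain a joint LLT for $\sum\varphi_j$, $\sum\psi_j$ and the area $\frac12\sum_{i<j}(\varphi_i\psi_j-\varphi_j\psi_i)$. Here $d=4$ without drift and $d=5$ with drift.

\subsection{Discrete groups of polynomial growth}
Let $\Gamma$ be an infinite finitely generated group of polynomial growth. Let $f:X\to\Gamma$ be a locally constant cocycle over a mixing subshift, and suppose that the skew product is topologically mixing. By Gromov's theorem, $\Gamma$ has a nilpotent normal subgroup $\Gamma_0$ of finite index. A choice of coset representatives turns the skew product into a $\Gamma_0$-extension of the mixing subshift $X\times(\Gamma_0\backslash\Gamma)$. This extension is aperiodic, since otherwise $\chi(h)v(x)$ would be a non-constant continuous eigenfunction. So Corollary \ref{Auto} also gives the LLT for such extensions.

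\section{Background}\label{SecBack}

\subsection{Mixing}

\begin{lemma}\label{Mix}
The following hold uniformly, for large $m$.

(a) Given the symbols in a block that ends before time $p$, the law of $x_{p+m}$ has density $1+O(\theta^m)$ with respect to $\mu_{p+m}$.

(b) Given the symbols outside $[p,p')$, the law of the symbols in $[p+m,p'-m)$ has density $1+O(\theta^m)$ with respect to its unconditional law.
\end{lemma}

\begin{proof}
Let $w$ be a word on $[j,p)$ and put $\varphi=\cL_j^{p-j}1_{[w]}$. By bounded distortion, $\|\varphi\|_\alpha\le C\sup\varphi\le C'\mu_p(\varphi)$. So \eqref{RPF} gives $\cL_p^m\varphi=\mu_p(\varphi)(1+O(\theta^m))$, which proves (a).

Let $w'$ be a word on $[p+m,p'-m)$. Its conditional probability given $w$ and $x_{p'}=x$ is
\[
\frac{\cL^{p'-p-m}_{p+m}(1_{[w']}\cL_p^m\varphi)(x)}{\cL_p^{p'-p}\varphi(x)}=(1+O(\theta^m))\,\cL^{p'-p-m}_{p+m}1_{[w']}(x).
\]
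The same estimate, applied to $w'$ in place of $w$, proves (b).
\end{proof}

\subsection{Lifting to a free group}
Let $s$ be the step of $\g$. Let $\f$ be the free $s$-step nilpotent Lie algebra on the vector space $\vv_1^s=\{(U_0,\dots,U_{s-1})\}$. We regard $\f$ also as a group, with Lebesgue measure as Haar measure. It is graded by bracket length, and we write $z=z_1+\dots+z_s$. Its dilations $\hat D_r$ are automorphisms. Define a homomorphism $\Pi_n:\f\to\g$ and a linear map $P_n$ by
\[
\Pi_n(U_0,\dots,U_{s-1})=\sum_i\frac{n^i}{i!}\ad_\m^iU_i,\qquad P_n=D_{\sqrt n}^{-1}\,\Pi_n\,\hat D_{\sqrt n}.
\]

Consider a bracket of $j$ generators lying in the slots $i_1,\dots,i_j$. The map $\Pi_n\hat D_{\sqrt n}$ sends it to $n^{k/2}$ times a fixed element of $\g_k$, where $k=\sum_l(2i_l+1)$. By definition, these elements span $\g_k$ modulo $\g_{k+1}$. Hence $P_n$ converges to a surjective homomorphism $P:\f\to G_\infty$. Each $P_n$ is onto, so the $P_n$ have linear right inverses which converge. We use them to lift elements of $G$ to $\f$.

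In particular, the norms $|g|_n=|D_{\sqrt n}^{-1}g|$ satisfy
\begin{equation}\label{Poly}
|gg'|_n\le C(1+|g|_n+|g'|_n)^s .
\end{equation}
We will also use the bound
\begin{equation}\label{Vol}
\int_H(1+|h^{(n)}|)^{-A}\,dh\le Cn^{d/2}\qquad\text{for $A$ large.}
\end{equation}
To see it, fix a compact neighborhood $\mathcal K$ of the identity in $G$. The sets $\{h:\pi(h)\in\mathcal Kg\}$ have uniformly bounded measure. So for $\Psi\ge0$ we have $\int_H\Psi(\pi h)\,dh\le C\int_G\sup_{\mathcal Kg}\Psi\,dg$. Now apply \eqref{Poly}.

Let $\f_0$ be the free $s$-step nilpotent Lie algebra on $\vv_1$. Let $\sigma:\g\to\f_0$ be a linear section of the natural projection which is the identity on $\vv_1$ and maps $[\g,\g]$ into $[\f_0,\f_0]$. For $t\in[0,1]$ let $\iota_t:\f_0\to\f$ be the homomorphism with $\iota_tU=(U,tU,\dots,t^{s-1}U)$ for $U\in\vv_1$. Then $\Pi_n\iota_t\sigma=e^{nt\ad_\m}$. For $0\le p\le p'\le n$ put
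\[
Z_{p,p'}=\hat D_{1/\sqrt n}\prod_{j=p}^{p'-1}\iota_{j/n}\,\sigma\big(\pi(f_j(x_j))e^{-\m}\big).
\]
The conjugations telescope, and we get
\begin{equation}\label{Lift}
P_nZ_{0,n}=D_{\sqrt n}^{-1}\tS_n .
\end{equation}
Before rescaling, the factors of $Z_{p,p'}$ are uniformly H\"older. Their first layers $\iota_{j/n}(\bar f_j-\m)$ are centered.

The product is a polynomial in its factors. So if two orbits have the same symbols in $[p,p'+K)$, their values of $Z_{p,p'}$ differ by $O(n^C\theta^K)$, after increasing $\theta$ if necessary. From now on $K=\lceil\log^2n\rceil$. This error is then smaller than any power of $1/n$.

\subsection{Moments}

\begin{lemma}\label{Mom}
Let $r\ge2$. Conditionally on $x_{p'}$, the $L^r$ norm of $(Z_{p,p'})_k$ is at most $C_r((p'-p)/n)^{k/2}$. If $c_j$ are linear maps of norm at most one, then the conditional $L^r$ norm of $\sum_{p\le j<p'}c_j(\bar f_j(x_j)-\m)$ is at most $C_r\sqrt{p'-p}$.
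\end{lemma}

\begin{proof}
Let $\ell=p'-p$, and let $\varphi_j$ be centered and uniformly H\"older. Put $u_p=0$ and $u_{j+1}=\cL_j(u_j+\varphi_j)$. The $u_j$ are bounded by \eqref{RPF}. The functions $M_j=\varphi_j+u_j-u_{j+1}\circ T_j$ satisfy $\cL_jM_j=0$. So, given $x_{p'}$, the $M_j(x_j)$ are bounded reverse martingale differences. Burkholder's inequality gives the second claim and the case $k=1$.

We now undo the rescaling. The second layer is $O(\ell)$ plus a linear image of $\sum_i\varphi_i\otimes\Sigma_i$, where $\Sigma_i=\sum_{i<j<p'}\varphi_j$ is a function of $x_{i+1}$. Insert the decomposition of $\varphi_i$. The martingale part is $O(\ell)$ in $L^r$ by Burkholder's inequality. The coboundary part is $O(\ell)$ by summation by parts.

For $k\ge3$ we use induction on $k$. Let $N_k(\ell)$ be the supremum of the $L^r$ norms of the $k$-th layer over intervals of length $\ell$. The $k$-th layer of a product of two elements is the sum of their $k$-th layers, plus a polynomial of weighted degree $k$ in their lower layers. Hence
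\[
N_k(\ell)\le N_k(\lfloor\ell/2\rfloor)+N_k(\lceil\ell/2\rceil)+C\ell^{k/2}.
\]
Since $k/2>1$, this gives $N_k(\ell)\le C\ell^{k/2}$.
\end{proof}

By Lemma \ref{Mom}, deleting $O(K)$ consecutive factors changes $Z_{0,n}$ by $o(1)$ in probability. Together with Lemma \ref{Mix}, this gives the following two facts. Rescaled products over disjoint time intervals are asymptotically independent. Also, for $a$ H\"older and $\Psi$ bounded and Lipschitz,
\begin{equation}\label{Ends}
\sup_x\big|\E[a(x_0)\Psi(Z_{0,n})\mid x_n=x]-\mu_0(a)\,\E\Psi(Z_{0,n})\big|\to0 .
\end{equation}

\subsection{Convergence in law}
We now prove Theorem \ref{CLT}, except for the claim about the density, which is proved in Section \ref{SecCoarse}.

For $p<p'$ we have $\tS_{p'}=\tS_p\cdot e^{p\ad_\m}(\tS_{p,p'})$, where $\tS_{p,p'}=\pi(S_{p,p'})e^{-(p'-p)\m}$. Apply Lemma \ref{Mom} and \eqref{Lift} to the system started at time $p$, with $p'-p$ in place of $n$. This shows that the $\vv_k$-component of $\tS_{p,p'}$ is $O((p'-p)^{k/2})$ in every $L^r$. So $V_n$ and $B_n$ are bounded and asymptotically equicontinuous, and convergent subsets exist.

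The same bound shows that the finite dimensional laws of $t\mapsto D_{\sqrt n}^{-1}\tS_{\lfloor nt\rfloor}$ are tight. Every limit $Y$ along a convergent set satisfies
\[
Y(t')=Y(t)*e^{t\partial}\zeta_{t,t'},
\]
where $\zeta_{t,t'}$ is independent of the past and its $\vv_k$-component is $O((t'-t)^{k/2})$ in every $L^r$. In particular $Y$ has a continuous version.

The map $e^{t\partial}$ is the identity modulo $\g_3$. So, by independence, the $\vv_1$-component of $\zeta_{t,t'}$ is centered with covariance $V(t')-V(t)$, and the $\vv_2$-component has mean $B(t')-B(t)$. Thus $V$ and $B$ are Lipschitz. By Taylor's formula, as in \cite{SV}, $Y$ solves the martingale problem of \eqref{SDE}. That equation is triangular and has a unique solution, which identifies the limit.

\section{Decay of the characteristic function}\label{SecFourier}

\begin{proposition}\label{Main}
There are $\delta,\kappa>0$ with the following property. Let $a$ be H\"older on $X_0$. Let $b$ be a smooth function on $\f$ which is bounded together with each of its derivatives. Let $\xi\in\g^*$ satisfy $|\xi|\le\delta$, and put
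\[
\eta=\xi\circ\Pi_n\circ\hat D_{\sqrt n},\qquad R=\max_k|\eta_k|,
\]
where $\eta_k$ is the restriction of $\eta$ to the $k$-th layer. If $g,h\in\f$ and $|g|,|h|\le R^\kappa$, then for all $A$ and all $x\in X_n$,
\[
\Big|\E\big[a(x_0)\,b(Z_{0,n})\,e^{i\eta(gZ_{0,n}h)}\mid x_n=x\big]\Big|\le C_AR^{-A}.
\]
The constants depend on $a$ and $b$ only through $\|a\|_\alpha$ and the bounds on $b$ and its derivatives.
\end{proposition}

The rest of this section is the proof. We may assume that $R$ is large. Since $R\le Cn^{s^2}$, $n$ is large too. We call a quantity \emph{negligible} if it is $O(R^{-A})$ for every $A$.

\subsection{Choice of scales}
Let $\ve>0$ be small, depending only on $G$, and let $\kappa=\ve^{2s}$. Let $k$ be the largest index with $|\eta_k|\ge R^{\ve^{2k-2}}$. Put $L=R^{\ve^{2k}}$ and $M=L^{1/\ve}$. Then
\begin{equation}\label{Scales}
|\eta_k|\ge M^{1/\ve},\qquad |\eta_i|\le L\ \ (i>k),\qquad|g|,|h|\le L,\qquad M\le n^{1/8}.
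\end{equation}
Below, the exponent $C$ in $L^C$ does not depend on $\ve$.

The \emph{windows} are the first $\lfloor M\rfloor$ consecutive time intervals of length $\Delta n=\lfloor n/(L^2M)\rfloor$. They lie in $[0,n/L^2]$, and $M^{-2}\le\Delta\le M^{-1}$.

Let $\varphi_0$ be a smooth compactly supported function on $\f$, equal to one on the unit ball. Define
\[
F(z)=\varphi_0(z/L)\,b(z)\,e^{i\eta(gzh)},\qquad F_j(x,z)=\E\big[a(x_0)F(Z_{0,j}z)\mid x_j=x\big].
\]
By Lemma \ref{Mom}, the cutoff changes the expectation in Proposition \ref{Main} negligibly. So it suffices to bound $F_n(x,0)$.

We write $\|\cdot\|$ for the norm of $L^2(\f)$, and $U_z\Psi=\Psi(z\,\cdot)$. The operators $U_z$ are unitary. We record two properties of the functions $F_j$.

The first is that
\begin{equation}\label{Local}
\text{\parbox{0.8\textwidth}{if $y,y'\in X_j$ have the same first $K$ symbols, then $F_j(y,\cdot)-F_j(y',\cdot)$ is negligible, both uniformly and in $L^2(\f)$.}}
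\end{equation}
Indeed, pair the preimages of $y$ and $y'$ that have the same first $j$ symbols. Their weights have ratio $1+O(\theta^K)$, and their values of $a$ and of $Z_{0,j}$ differ by $O(n^C\theta^K)$. The function $F$ is supported in a ball of radius $CL$, and its Lipschitz constant is at most $R^C$.

Second, for $p<p'$ we have $F_{p'}(x,z)=\E[F_p(x_p,Z_{p,p'}z)\mid x_{p'}=x]$. Hence the energies $\mathcal E_j=\E\|F_j(x_j,\cdot)\|^2$ satisfy
\begin{equation}\label{Diss}
\mathcal E_p-\mathcal E_{p'}=\E\big\|F_p(x_p,Z_{p,p'}\,\cdot)-F_{p'}(x_{p'},\cdot)\big\|^2 .
\end{equation}

\subsection{Approximate eigenfunctions}

\begin{lemma}\label{Eigen}
Fix $C_0$. Let $z\in\f$ satisfy $z_i=0$ for $i<k$ and $|z|\le C_0M^{-1/2}$. Put $\omega=e^{i\eta(z_k)}$. For every $A$ there is $r$ such that, uniformly in $j$, $x$ and $z$,
\[
\|(U_z-\omega)^rF_j(x,\cdot)\|=O(R^{-A}).
\]
\end{lemma}

\begin{proof}
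Put $z'=Z_{0,j}zZ_{0,j}^{-1}$. Then
\[
(U_z-\omega)^rF_j(x,\cdot)=\E\big[a(x_0)\,\big((U_{z'}-\omega)^rF\big)(Z_{0,j}\,\cdot)\mid x_j=x\big].
\]
The event $|Z_{0,j}|>L$ has negligible conditional probability, and $\|F\|\le L^C$. So we may assume that $|Z_{0,j}|\le L$. Then $z'$ has the same components as $z$ up to degree $k$, and $|z'|\le L^CM^{-1/2}$.

The function $(U_{z'}-\omega)^rF$ is supported in a ball of radius $C_rL^C$. Let $y$ be a point of this ball, and let $y(t)$ be the group product of $tz'$ and $y$. By the Campbell--Hausdorff formula,
\[
\eta(gy(t)h)=\eta(gyh)+t\,\eta(z_k)+e(t),
\]
where the polynomial $e$ involves only the $\eta_i$ with $i>k$, and each of its terms contains $tz'$. By \eqref{Scales}, the polynomials $e(t)$ and $y(t)-y$ have degree at most $s$, and their coefficients are at most $C_rL^CM^{-1/2}$. If $\ve$ is small, this is at most $C_rM^{-1/4}$.

Therefore the $r$-th derivative of $t\mapsto e^{-it\eta(z_k)}F(y(t))$ on $[0,r]$ is $O(M^{-r/(4s)})$. The $r$-th finite difference of this function at $0$ has modulus $|(U_{z'}-\omega)^rF(y)|$. So $\|(U_{z'}-\omega)^rF\|\le C_rL^CM^{-r/(4s)}$. Now take $r$ large.
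\end{proof}

\subsection{Commutators with a nontrivial phase}
Fix a window $[p,p')$ and an admissible word $w$ on $[p,p+K)$. For an interval $I\subset[p+K,p')$, choose $y\in X_p$ according to $\mu_p(\cdot\mid[w])$. Obtain $y'$ from $y$ by resampling the symbols in $I$ according to their conditional law given the other symbols. Then $y'$ has the same law as $y$, and the two orbits coincide from time $p'$ on. Put
\[
\alpha_I=Z_{p,p'}(y)\,Z_{p,p'}(y')^{-1}.
\]

\begin{lemma}\label{Comm}
Suppose that $\delta$ is small. There are $c,C_0>0$ such that, for every window and every $w$, one can choose intervals $I_1,\dots,I_k$ with the following property. Let $\alpha_1,\dots,\alpha_k$ be independent, with $\alpha_i$ distributed as $\alpha_{I_i}$. Let $z=[\alpha_1,[\alpha_2,\dots,\alpha_k]]$ be their group commutator, with $z=\alpha_1$ if $k=1$. Then, with probability at least $c$,
\[
|z|\le C_0M^{-1/2}\quad\text{and}\quad c\le|\eta(z_k)|\le1 .
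\]
\end{lemma}

\begin{proof}
\emph{Step 1: the positions of the intervals.} For $t\in[0,1]^k$ consider the multilinear form on $\vv_1$
\begin{align*}
\Lambda_t(U_1,\dots,U_k)&=\eta\big([\iota_{t_1}U_1,[\dots,\iota_{t_k}U_k]]\big)\\
&=n^{k/2}\,\xi\big([e^{nt_1\ad_\m}U_1,[\dots,e^{nt_k\ad_\m}U_k]]\big).
\end{align*}
It is a polynomial in $t$ of degree at most $s^2$, and its coefficients determine $\eta_k$. So its maximum on any cube of side $\Delta/3$ is at least $c\Delta^{s^2}|\eta_k|$. We can therefore choose $t$ such that each $nt_i$ lies in the middle third of the window and
\begin{equation}\label{Lower}
\lambda:=|\Lambda_t|\ge cM^{-2s^2}|\eta_k| .
\end{equation}

We also need an upper bound for $\lambda$. At $t=0$ we have $|\Lambda_0|\le C\delta n^{k/2}$. Differentiating in $t_i$ inserts a bracket with $n\m$. Since $\m\in\vv_1$, the result is $\sqrt n$ times a value of $\eta_{k+1}$ on a bounded element. It vanishes if $k=s$. So $|\partial_{t_i}\Lambda_t|\le C\sqrt n\,L$. As $t_i\le L^{-2}$, we obtain
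\begin{equation}\label{Upper}
\lambda\le C(\delta+L^{-1})\,n^{k/2}.
\end{equation}

Let $I_i$ be the interval of length $\ell=\lfloor n(C_1\lambda)^{-2/k}\rfloor$ starting at $\lfloor nt_i\rfloor$. The constant $C_1$ is chosen in Step 3. By \eqref{Upper}, $\ell$ exceeds any prescribed constant if $\delta$ is small and $R$ is large. By \eqref{Scales} and \eqref{Lower}, for small $\ve$ we have
\begin{equation}\label{Short}
\ell/n\le M^{-10s^2}.
\end{equation}
So $I_i$ lies in the window, at distance more than $2K$ from its left end.

\emph{Step 2: the abelian part.} Let $(y,y')$ be the pair that defines $\alpha_i$. Let $W_i$ be the difference of the values of $\bar S_{p,p'}$ at $y$ and at $y'$. Put $\Sigma=\sum_{j\in I_i}(\bar f_j-\m)$. By H\"older continuity,
\[
W_i=\Sigma(y)-\Sigma(y')+O(1).
\]
By Lemma \ref{Mix}(b), the conditional mean of $\Sigma$ given the symbols outside $I_i$ is $O(1)$. By Lemma \ref{Mix}(a), conditioning on $w$ changes the law of $\Sigma$ by a factor between $1/2$ and $2$. Finally, $y$ and $y'$ are conditionally independent given the symbols outside $I_i$. So Assumption \ref{Var} and Lemma \ref{Mom} give, for large $\ell$ and all unit vectors $u$,
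\begin{equation}\label{W}
\E\langle u,W_i\rangle^2\ge c\ell,\qquad\E|W_i|^4\le C\ell^2 .
\end{equation}

On $I_i$ we have $\iota_{j/n}-\iota_{t_i}=O(\ell/n)$, and the terms to the left of $I_i$ decay exponentially with their distance from $I_i$. Hence, by Lemma \ref{Mom}, the first layer of $\alpha_i$ equals $n^{-1/2}\iota_{t_i}W_i$, up to an error which is $O((\ell/n)^{3/2})$ in $L^4$.

\emph{Step 3: the commutator.} The element $z$ has no components of degree less than $k$, and $z_k$ is the Lie bracket of the first layers of the $\alpha_i$. Put $\Theta=n^{-k/2}\Lambda_t(W_1,\dots,W_k)$ and $\varrho=\lambda(\ell/n)^{k/2}$. By independence and \eqref{W},
\[
\E\Theta^2\ge c\varrho^2,\qquad\E\Theta^4\le C\varrho^4 .
\]
By Step 2, \eqref{Lower} and \eqref{Short},
\[
\E|\eta(z_k)-\Theta|\le C|\eta_k|(\ell/n)^{k/2+1}\le CM^{-8s^2}\varrho .
\]
The Paley--Zygmund and Markov inequalities show that $c\varrho\le|\eta(z_k)|\le C_1\varrho$ with probability at least $2c$. These constants do not depend on $\ell$. Our choice of $\ell$ then gives $c'\le|\eta(z_k)|\le1$.

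It remains to bound $|z|$. The product of the first $2K$ factors of $Z_{p,p'}$ has norm $O(K/\sqrt n)=O(\Delta^{1/2})$. By Lemmas \ref{Mix}(a) and \ref{Mom}, the product of the other factors has norm $O(\Delta^{1/2})$ in $L^2$, given $w$. So if $C_0$ is large, then $|z|\le C_0M^{-1/2}$ outside an event of probability $c$.
\end{proof}

\subsection{Proof of Proposition \ref{Main}}
Fix $A$, a window $[p,p')$ and a word $w$. Choose $y_w\in[w]$ and put $\Psi=F_p(y_w,\cdot)$. Let $\mathcal D(w)$ be the expectation in \eqref{Diss}, conditioned on $w$.

The orbits of $y$ and $y'$ agree at time $p'$, and both points have law $\mu_p(\cdot\mid[w])$. Compare $\Psi(Z_{p,p'}(y)\,\cdot)$ and $\Psi(Z_{p,p'}(y')\,\cdot)$ with $F_{p'}(x_{p'},\cdot)$ and use \eqref{Local}. We get
\begin{equation}\label{Inv}
\E\|U_{\alpha_i}\Psi-\Psi\|^2\le C\mathcal D(w)+O(R^{-A}).
\end{equation}
The function $z\mapsto\|U_z\Psi-\Psi\|$ is symmetric and subadditive. So the commutator $z$ of Lemma \ref{Comm} satisfies \eqref{Inv} as well, with a larger constant.

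On the event of Lemma \ref{Comm} we have $|\omega-1|\ge c$. Split the spectrum of $U_z$ into the points within $c/2$ of $1$ and the rest. This gives
\[
\|\Psi\|\le\frac2c\,\|U_z\Psi-\Psi\|+\Big(\frac2c\Big)^r\|(U_z-\omega)^r\Psi\| .
\]
By Lemma \ref{Eigen}, the last term is $O(R^{-A})$ for a suitable $r$. The event has probability at least $c$. Hence $\|\Psi\|^2\le C\mathcal D(w)+O(R^{-A})$.

Averaging over $w$ and using \eqref{Local} and \eqref{Diss}, we obtain
\[
\mathcal E_{p'}\le(1-c)\,\mathcal E_p+O(R^{-A}).
\]
There are $\lfloor M\rfloor$ windows, and $\mathcal E_0\le L^C$. So the energy at the end $p_*$ of the last window is negligible.

It remains to pass to a pointwise bound. Right translations commute with the evolution. So $|F_{p_*}(y,zz')-F_{p_*}(y,z)|\le R^C|z'|$ for $|z'|\le1$. It follows that
\[
\sup_z|F_{p_*}(y,z)|\le R^C\|F_{p_*}(y,\cdot)\|^{c},\qquad c=\frac{2}{2+\dim\f}.
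\]
By \eqref{Local}, the left side depends only on the first $K$ symbols of $y$, up to a negligible error. Since $p_*\le n/2$, Lemma \ref{Mix}(b) applies to these symbols, and
\[
|F_n(x,0)|\le\E\big[\sup_z|F_{p_*}(x_{p_*},z)|\ \big|\ x_n=x\big]\le R^C\mathcal E_{p_*}^{c/2}+O(R^{-A}).
\]
So $F_n(x,0)$ is negligible. \qed

\section{Local limit theorem at a coarse scale}\label{SecCoarse}

Irreducibility is not assumed in this section. Let $\rho$ be a Schwartz function on $\g$ whose Fourier transform is supported in $\{|\xi|\le\delta\}$. Fix a H\"older function $a$ and $g\in G$. For $x\in X_n$ and $h\in G$ put
\[
I_n(x,h)=n^{d/2}\,\E\big[a(x_0)\,\rho(g\tS_nh^{-1})\mid x_n=x\big].
\]

\begin{proposition}\label{Coarse}
(a) For every $A$ we have $|I_n(x,h)|\le C_A(1+|h|_n)^{-A}$.

(b) Let $\mathcal N$ be convergent. Then $Y(1)$ has a smooth, rapidly decreasing density $q$. If $D_{\sqrt n}^{-1}h_n\to y$ along a subset of $\mathcal N$, then, uniformly in $x$,
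\[
I_n(x,h_n)\to q(y)\,\mu_0(a)\int_G\rho .
\]
\end{proposition}

\begin{proof}
Let $\hat g,\hat h\in\f$ be the lifts of $D_{\sqrt n}^{-1}g$ and $D_{\sqrt n}^{-1}h$. Put $\xi'=\xi\circ D_{\sqrt n}$. Then $d\xi'=n^{d/2}d\xi$, and the functional $\eta=\xi'\circ P_n$ of Proposition \ref{Main} has norm comparable to $|\xi'|$. By \eqref{Lift} and Fourier inversion,
\begin{multline}\label{FI}
n^{d/2}\,\E\big[a\,b(Z_{0,n})\,\rho(g\tS_nh^{-1})\mid x_n=x\big]\\
=\int\hat\rho(\xi)\,\E\big[a\,b(Z_{0,n})\,e^{i\eta(\hat gZ_{0,n}\hat h^{-1})}\mid x_n=x\big]\frac{d\xi'}{(2\pi)^{\dim\g}} .
\end{multline}

(a) Put $N=1+|h|_n$. For bounded $N$, take $b=1$ and apply Proposition \ref{Main}.

For large $N$, take $b(z)=1-\varphi_0(z/N^\beta)$ with $\beta>0$ small. If $b(Z_{0,n})\ne1$, then $|\tS_n|_n\le CN^\beta$. By \eqref{Poly}, this forces $|g\tS_nh^{-1}|_n\ge N^\beta$. So $\rho(g\tS_nh^{-1})=O((\sqrt n\,N^\beta)^{-A})$ for every $A$, and we may insert $b$ in $I_n$.

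The expectation on the right of \eqref{FI} is $O(N^{-A})$ for every $A$, by Lemma \ref{Mom}. It is $O(|\xi'|^{-A})$ for $|\xi'|\ge CN^{1/\kappa}$, by Proposition \ref{Main}. Integrating these two bounds gives (a).

(b) It suffices to argue along subsequences on which $Z_{0,n}$ converges in law, say to $Z$. Then $PZ$ has the law of $Y(1)$. Take $b=1$. We have $\hat g\to0$. For fixed $\xi'$ we have $\xi\to0$, and by \eqref{Ends} the expectation in \eqref{FI} tends to $\mu_0(a)\,\E e^{i\xi'(Y(1)*y^{-1})}$.

By Proposition \ref{Main}, this limit decreases rapidly in $\xi'$ and the convergence is dominated. The case $y=0$ shows that $q$ exists and is smooth. In general, the limit of \eqref{FI} is $\mu_0(a)\int\rho$ times the density of $Y(1)*y^{-1}$ at the origin. This density equals $q(y)$, because translations preserve Lebesgue measure. The rapid decrease of $q$ now follows from (a).
\end{proof}

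This completes the proof of Theorem \ref{CLT}.

From now on we fix a function $\rho$ as above which is even, strictly positive and of integral one. For example, convolve a Gaussian with an even nonnegative Schwartz function whose Fourier transform has small support. For $g\in G$ and $k\in H$ put $\rho_g(k)=\rho(\pi(k)g^{-1})$. Inversion in $G$ is $U\mapsto-U$, so
\begin{equation}\label{Link}
n^{d/2}\hL^n(a\otimes\rho_g)(x,h)=I_n\big(x,\pi(h)e^{-n\m}\big).
\end{equation}

\section{Local limit theorem in the irreducible case}\label{SecLLT}

\subsection{Tail functions}
A \emph{tail function} is a bounded measurable function on $X_0\times H$ which, for every $n$, has the form $u_n\circ\hT^n$ almost everywhere. Left translations in $H$ commute with the skew products, so they preserve tail functions.

\begin{lemma}\label{Char}
Every proper closed subgroup $H_0$ of $H$ lies in the kernel of a nontrivial character.
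\end{lemma}

\begin{proof}
Otherwise $H_0[H,H]$ is dense, by Pontryagin duality. We show by induction on the step $r$ of $H$ that this implies $H_0=H$. The case $r=1$ is clear.

For $r\ge2$, an $r$-fold commutator depends continuously on its entries, and only on their classes modulo $[H,H]$. So $H_0$ contains all $r$-fold commutators. It therefore contains the closure of the last nontrivial term of the lower central series. Pass to the quotient by this subgroup.
\end{proof}

\begin{proposition}\label{Exact}
If $(f_j)$ is irreducible, then every tail function is constant.
\end{proposition}

\begin{proof}
Let $a$ be H\"older with $\mu_0(a)=0$. By Proposition \ref{Coarse}, \eqref{Link} and \eqref{Vol}, $\hL^n(a\otimes\rho_e)\to0$ in $L^1$ along any convergent set. Pairing with $u_n$ shows that, for every tail function $u$,
\begin{equation}\label{Avg}
x\mapsto\int_H\rho_e(k)\,u(x,k)\,dk\quad\text{is constant almost everywhere.}
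\end{equation}

Suppose that $u$ is a non-constant tail function. After a convolution on the left, we may assume that $u(x,\cdot)$ is continuous for every $x$. Give $C(H)$ the compact-open topology, which makes it a Polish space. The group $H$ acts on it continuously by right translations $R_k$. Define
\[
\beta:X_0\times H\to C(H),\qquad\beta(x,h)=\big(k\mapsto u(x,kh)\big).
\]
Then $\beta(x,kh)=R_k\beta(x,h)$. Also, $\Psi\circ\beta$ is a tail function for every bounded Borel function $\Psi$ on $C(H)$.

Apply \eqref{Avg} to $\Psi\circ\beta$, for a countable family of functions $\Psi$ that separates measures. We find that the nonzero finite measure
\[
\int_H\rho_e(k)\,\delta_{R_k\beta(x,e)}\,dk
\]
is the same for almost all $x$. It is carried by the orbit of $\beta(x,e)$. So almost all values of $\beta$ lie in the orbit of a single $\beta_*\in C(H)$.

Since $u$ is not constant, neither is $\beta_*$. So its stabilizer is a proper closed subgroup of $H$. By Lemma \ref{Char}, some character $\chi\ne1$ is trivial on the stabilizer. The formula $\Psi(R_k\beta_*)=\chi(k)$ defines a Borel function on the orbit.

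The tail function $w=\Psi\circ\beta$ has modulus one and satisfies $w(x,kh)=\chi(k)w(x,h)$. So $w=w_j\circ\hT^j$ with $w_j(x,h)=\chi(h)v_j(x)$. The relation $w_j=w_{j+1}\circ\hT_j$ is \eqref{Cohom}. This contradicts irreducibility.
\end{proof}

\subsection{Proof of Theorem \ref{LLT}}
Every $\phi\in C_c(X_0\times H)$ is bounded by a multiple of $1\otimes\rho_e$. By Proposition \ref{Coarse}, the expression in \eqref{LLTeq} is uniformly small when $|h^{(n)}|$ is large. So it suffices to consider a subsequence of $\mathcal N$, and points $(x_n,h_n)$ with $h_n^{(n)}\to y$. We must show that the positive functionals
\[
\nu_n(\phi)=n^{d/2}\hL^n\phi(x_n,h_n)
\]
converge vaguely to $q(y)\,\mu_0\times dh$. They are locally bounded, so we may assume that they converge to a Radon measure $\nu$.

Proposition \ref{Coarse}(a) also applies to $(1+|U|^2)\rho(U)$. So $\rho_g$ is uniformly integrable with respect to the $\nu_n$. Hence, for all H\"older $a$ and all $g\in G$,
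\begin{equation}\label{Nu}
\nu(a\otimes\rho_g)=q(y)\,\mu_0(a).
\end{equation}

Let $\psi\in C_c(H)$ be nonnegative, and let $\psi*\nu$ be the average of the left translates of $\nu$ with weight $\psi$. Since $\rho$ is even and positive, $\psi(hk^{-1})\le C_\psi\,\rho_{\pi(h)}(k)$. So \eqref{Nu} shows that $\psi*\nu$ has a bounded density $u$ with respect to $\mu_0\times dh$.

We claim that $u$ is a tail function. If $\phi\in C_c$ and $\hL^m\phi=0$, then $\nu_n(\phi)=0$ for $n\ge m$, so $\nu(\phi)=0$. The same holds for the left translates of $\phi$. Hence $\int u\phi=0$.

Now let $\phi\in C_c$ be arbitrary. The function $\phi-(\hL^m\phi)\circ\hT^m$ belongs to $C_c$ and is annihilated by $\hL^m$. So $\int u\phi=\int u\cdot(\hL^m\phi)\circ\hT^m$. This means that $u=(\hL^mu)\circ\hT^m$, which proves the claim.

By Proposition \ref{Exact}, $u$ is constant. Letting $\psi$ run through an approximate identity, we get $\nu=c\,\mu_0\times dh$. By \eqref{Nu}, $c\int_H\rho(\pi(k)g)\,dk=q(y)$ for every $g\in G$. Averaging over $g\in\pi(H)\backslash G$ gives $c=q(y)$. This proves \eqref{LLTeq}.

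Conversely, \eqref{LLTeq} and \eqref{Vol} show that $\hL^n\phi\to0$ in $L^1$ along $\mathcal N$ whenever $\int\phi=0$. So all tail functions are constant. A solution of \eqref{Cohom} would give the non-constant tail function $\chi(h)v_0(x)$. \qed

\section{Irreducible systems}\label{SecIrr}

\subsection{A single map}
We prove Corollary \ref{Auto}. Assumption \ref{Drift} is clear. The covariance of $\bar S_\ell$ is $\ell\Sigma+O(1)$ for some matrix $\Sigma$. If $\Sigma u=0$ with $u\ne0$, then $\langle u,\bar f\rangle$ is H\"older cohomologous to a constant \cite[Chapter 4]{PP}. Since $\pi(H)$ is cocompact, the character $e^{it\langle u,\bar h\rangle}$ is nontrivial for some $t$. This contradicts aperiodicity. So Assumption \ref{Var} holds, and $V_n(t)\to t\Sigma$.

Let $b_\ell$ be the mean of the $\vv_2$-component of $\tS_\ell$. Modulo $\g_3$, the difference $b_{\ell+\ell'}-b_\ell-b_{\ell'}$ is half the expected bracket of two adjacent centered sums. This is bounded, by \eqref{RPF}. So $b_\ell/\ell$ converges and $\mathbb N$ is convergent.

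Finally, aperiodicity implies that the twisted operator $\cL_\chi$ has spectral radius less than one for every $\chi\ne1$ \cite[Theorem 4.5]{PP}. So $(f)$ is irreducible by \eqref{Twist}, and Theorem \ref{LLT} applies. \qed

\subsection{Closed geodesics}
We prove Theorem \ref{Geod}. By \cite{Bo}, the geodesic flow is coded by a suspension over a transitive subshift with a positive H\"older roof $r$. The periodic orbits correspond to the closed geodesics, apart from $O(e^{\mathsf h't})$ exceptions of length at most $t$, where $\mathsf h'<\mathsf h$. There is a locally constant $\Gamma$-valued function $\psi$ whose product $\psi_n$ along a periodic orbit represents the class of the geodesic \cite{DoS}.

We first refine the coding. Take two primitive null-homologous closed geodesics that are coded bijectively. They exist by the abelian case of the theorem. Choose a long cylinder which the first visits once per period and the second avoids. By inserting extra cross-sections above this cylinder, we make the two symbolic periods coprime. The subshift is then mixing.

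After adding a coboundary to $r$, we may pass to the one sided shift. Let $\mu$ be the Gibbs measure of $-\mathsf hr$, a potential of pressure zero. Let $H=\Gamma\times\R$ and $f=(\psi,r)$. The measure of maximal entropy is invariant under reversal of the velocity. So $\bar\psi$ has mean zero, and the drift $(0,\mu(r))$ is central. The exponent in Corollary \ref{Auto} is therefore $(d+1)/2$.

Let us check aperiodicity. Suppose that $\chi(\psi)e^{i\tau r}=c\,v/v\circ T$ with $v$ H\"older. The locally constant factor cancels in the temporal distance function. So, on a small cylinder, $\tau$ times the temporal distance lies in $2\pi\mathbb Z$. The temporal distance is small on small cylinders. It does not vanish identically on any of them, because the flow is contact. Hence $\tau=0$.

Now $\chi(\psi_n)=c^n$ on every orbit of period $n$. The two null-homologous orbits give $c=1$. Then $\chi$ is trivial on the class of every closed geodesic, so $\chi=1$.

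For $\varphi\in C_c(\R)$ with $\varphi\ge0$, put
\[
\mathcal Z_n(t)=\sum_{T^ny=y,\ \psi_n(y)=\gamma}e^{-\mathsf hr_n(y)}\,\varphi(t-r_n(y)),
\]
where $r_n$ is the Birkhoff sum of $r$. For each word $w$ of length $m$, fix $x_w\in[w]$. The points of period $n\ge m$ in $[w]$ correspond bijectively to the points of $T^{-n}x_w\cap[w]$. Corresponding points agree in their first $n+m$ symbols. So $\mathcal Z_n(t)$ lies between the two sums
\[
(1\pm C\theta^m)\sum_w\hL^n\big(1_{[w]}\otimes1_{\{e\}}\otimes\varphi^\pm\big)\big(x_w,(\gamma,t)\big),
\]
where $\varphi^\pm\in C_c(\R)$ are upper and lower approximations of $\varphi$ that converge to it as $m\to\infty$.

Put $u_n=(t-n\mu(r))/\sqrt n$. Corollary \ref{Auto} gives, uniformly in $t$,
\[
n^{(d+1)/2}\mathcal Z_n(t)=C\,q(0,u_n)\int\varphi+o(1)\,(1+|u_n|)^{-2}.
\]
Only $n\asymp t$ contribute. So a Riemann sum gives
\[
\sum_n\frac{\mathcal Z_n(t)}{n}\sim C'\,t^{-1-d/2}\int q(0,u)\,du\int\varphi .
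\]
Here $q>0$. Indeed, $\partial=0$ and the diffusion directions generate $G_\infty$, so Bony's maximum principle applies \cite{Bony}.

Non-primitive orbits and the exceptions of the coding contribute an exponentially small amount. So the same asymptotics hold for $\sum e^{-\mathsf h\ell}\varphi(t-\ell)$, summed over the lengths $\ell$ of the geodesics being counted. Let $\varphi(u)$ approximate $e^{-\mathsf hu}1_{[0,1]}(u)$. This counts the geodesics with length in $[t-1,t]$. Summing over unit intervals proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{Al} G. Alexopoulos, \emph{Random walks on discrete groups of polynomial volume growth}, Ann. Probab. 30 (2002).

\bibitem{BB} T. B\'enard, E. Breuillard, \emph{Local limit theorems for random walks on nilpotent Lie groups}, preprint (2023).

\bibitem{Bony} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).

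\bibitem{Bo} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973).

\bibitem{Br} E. Breuillard, \emph{Local limit theorems and equidistribution of random walks on the Heisenberg group}, Geom. Funct. Anal. 15 (2005).

\bibitem{DiH} P. Diaconis, R. Hough, \emph{Random walk on unipotent matrix groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{DH} D. Dolgopyat, Y. Hafouta, \emph{Local limit theorems for expanding maps}, arXiv:2407.08690.

\bibitem{DS} D. Dolgopyat, O. Sarig, \emph{Local limit theorems for inhomogeneous Markov chains}, Lecture Notes in Mathematics, Springer, 2023.

\bibitem{DoS} R. Dougall, R. Sharp, \emph{Anosov flows, growth rates on covers and group extensions of subshifts}, Invent. Math. 223 (2021).

\bibitem{Gu} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).

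\bibitem{GH} Y. Guivarc'h, J. Hardy, \emph{Th\'eor\`emes limites pour une classe de cha\^ines de Markov et applications aux diff\'eomorphismes d'Anosov}, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).

\bibitem{Ha1} Y. Hafouta, \emph{Statistical properties of Markov shifts: part II--LLT}, arXiv:2510.24244.

\bibitem{Ha2} Y. Hafouta, \emph{Local limit theorem and Edgeworth expansions for inhomogeneous random walks on $GL(d,\R)$}, arXiv:2608.02897.

\bibitem{Ho} R. Hough, \emph{The local limit theorem on nilpotent Lie groups}, Probab. Theory Related Fields 174 (2019).

\bibitem{Is} S. Ishiwata, \emph{A Berry--Esseen type theorem on nilpotent covering graphs}, Canad. J. Math. 56 (2004).

\bibitem{Ka} A. Katsuda, \emph{An extension of the Floquet--Bloch theory to nilpotent groups and its applications}, preprint.

\bibitem{KM} D. Kelly, I. Melbourne, \emph{Smooth approximation of stochastic differential equations}, Ann. Probab. 44 (2016).

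\bibitem{LP} \'E. Le Page, \emph{Th\'eor\`emes quotients pour certaines marches al\'eatoires}, C. R. Acad. Sci. Paris S\'er. A 279 (1974).

\bibitem{PP} W. Parry, M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem{Sh} R. Sharp, \emph{Closed orbits in homology classes for Anosov flows}, Ergodic Theory Dynam. Systems 13 (1993).

\bibitem{SV} D. Stroock, S. R. S. Varadhan, \emph{Limit theorems for random walks on Lie groups}, Sankhy\=a Ser. A 35 (1973).

\bibitem{Va} P. Varj\'u, \emph{Random walks in Euclidean space}, Ann. of Math. 181 (2015).

\bibitem{Wa} H.-C. Wang, \emph{Discrete subgroups of solvable Lie groups I}, Ann. of Math. 64 (1956).

\end{thebibliography}

\end{document}
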